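\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\diag}{\operatorname{diag}}
\numberwithin{equation}{section}

\begin{document}
\title[The $L^p$ spectrum of constant coefficient operators]{The $L^p$ spectrum of differential operators with constant coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the spectrum on $L^p(\R^n)$, $1\le p<\infty$, of a scalar differential operator $P(D)$ with constant coefficients is either the closure of $P(\R^n)$ or the whole complex plane. Iha and Schubert proved this in 1970 for symbols tending to infinity. We make no assumption on the polynomial $P$.

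We also characterize the symbols with non-dense range for which the resolvent set is non-empty for some $p\neq 2$. There must exist finitely many affine coordinate systems such that, at each point, all the monomials of $P$ in one of these systems are bounded by a fixed power of $2+|P|$. The coordinate systems are obtained by resolving the singularities of a family of ellipsoids attached to $P$.
\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a polynomial on $\R^n$ with complex coefficients, and let $D=-i\nabla$. For $1\le p<\infty$, let $\sigma_p(P)$ be the spectrum of $P(D)$ on $L^p(\R^n)$, with domain $\{f\in L^p: P(D)f\in L^p\}$. It always contains
$$
\Sigma:=\overline{P(\R^n)},
$$
and $\sigma_2(P)=\Sigma$. Which sets can occur when $p\ne2$?

For elliptic $P$ one has $\sigma_p(P)=\Sigma$, see Balslev \cite{Bal} and Schechter \cite{Sch}. Iha and Schubert \cite{IS} proved that if $|P(\xi)|\to\infty$ as $|\xi|\to\infty$, then $\sigma_p(P)$ is either $\Sigma$ or $\C$. They also showed that the answer may depend on $p$.

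When $P$ stays bounded on an unbounded set, the geometry of that set matters. Using Fefferman's argument for the ball multiplier \cite{Fef}, Kenig and Tomas \cite{KT1,KT2} found second order operators, such as the Schr\"odinger operator with symbol $\xi_2-\xi_1^2$, whose spectrum is $\C$ for every $p\neq2$. Ruiz \cite{Rui} studied the corresponding multipliers in the plane. Albrecht and Ricker \cite{AR1,AR2,AR3} treated several classes of symbols by constructing functional calculi. To our knowledge, it has remained open whether the alternative of Iha and Schubert holds for every polynomial, and no criterion for $\sigma_p(P)\neq\C$ was known in arbitrary degree and dimension. General principles do not decide the question, since Fourier multipliers can have an $L^p$ spectrum strictly larger than the closure of their range \cite{Zaf}.

\medskip
Three symbols in the plane show what has to be distinguished.

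\smallskip\noindent
{\bf Example.} For each of the following polynomials, consider the large ellipses on which $P$ is bounded.

1) For $P=\xi_1\xi_2$ they can be taken with the coordinate axes as their axes. The function $(P-i)^{-1}$ is a multiplier of $L^p$ for $1<p<\infty$, by the Marcinkiewicz theorem.

2) For $P=\xi_1\xi_2(\xi_1+\xi_2)$ one pair of axes is not enough. At a given point, take as coordinates $a,b$ the two factors of smallest absolute value. Then $P=\pm a^2b\pm ab^2$, and both monomials are at most $|P|$ in absolute value at that point.

3) For $P=\xi_2-\xi_1^2$ the ellipses follow a parabola. They are carried into one another by a unipotent group, and finitely many coordinate systems cannot describe them.

\medskip
We will see that this is the only distinction to be made. A \emph{frame} is an $n$-tuple $\ell=(\ell_1,\dots,\ell_n)$ of real affine functions forming a coordinate system on $\R^n$. Given a frame, we write
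$$
P=\sum_\alpha c_\alpha\ell^\alpha \qquad\text{and}\qquad S_\ell:=\sum_\alpha|c_\alpha|^2\ell^{2\alpha}.
$$
We say that $P$ satisfies \emph{condition} (M) if there exist a finite set $\Lambda$ of frames and constants $C,N$ such that
\begin{equation}\tag{M}
\min_{\ell\in\Lambda}S_\ell(\xi)\le C\,(1+|P(\xi)|)^N\qquad\text{for all }\xi\in\R^n .
\end{equation}
For instance, (M) holds with a single frame when $|P|\to\infty$.

Our main result is the following.

\medskip\noindent
{\bf Theorem \ref{thm:main}.} {\em For every polynomial $P$ on $\R^n$ and every $1\le p<\infty$, either $\sigma_p(P)=\Sigma$ or $\sigma_p(P)=\C$.}

\medskip
It comes with a criterion, which is part of Theorem \ref{thm:criterion}.

\medskip\noindent
{\bf Criterion.} {\em If $P$ satisfies {\rm (M)}, then $\sigma_p(P)=\Sigma$ for all $p$ in a neighbourhood of $2$. Otherwise $\sigma_p(P)=\C$ for all $p\neq2$.}

\medskip
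Under (M) we do not determine the exact range of $p$ for which $\sigma_p(P)=\Sigma$. We do show that rapidly decreasing smooth functions of $P(D)$ are then bounded on every $L^p$ with $1<p<\infty$. Two concrete consequences are given in Corollaries \ref{cor:homogeneous} and \ref{cor:evolution}. If $P$ is homogeneous and its real zero set is not a finite union of linear subspaces, then $\sigma_p(P)=\C$ for all $p\ne2$. If $P\ge0$ and $e^{-P(D)}$ is bounded on one $L^p$ with $p\neq2$, then it is bounded on $L^q$ for all $1<q<\infty$.

\medskip
The main task is to prove that (M) is necessary. At each point $\xi$ we choose a maximal ellipsoid on which $P$ varies by a bounded amount. It is the image of the unit ball under an affine map $g(\xi)$. After blowings-up, $g$ becomes meromorphic, with poles along a normal crossing divisor. Consider a component of the divisor along which $P$ is generically finite. If $g^{-1}dg$ had a pole worse than logarithmic there, its leading coefficient would be a nilpotent symmetry of a rescaled limit of $P$. A Besicovitch set excludes such a symmetry. It follows that the module of affine functions bounded on the ellipsoids is stable under the Euler vector fields. It therefore has a monomial basis, and this basis is the frame we want. The eigenvalues and axes of the ellipsoids never have to be computed.

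\medskip
Section \ref{s:prelim} fixes notation and states the form of resolution of singularities that we use. Section \ref{s:mult} contains the facts about multipliers, and Section \ref{s:ell} constructs the ellipsoids. Section \ref{s:rigid} proves the Rigidity Lemma, which excludes nilpotent symmetries. Section \ref{s:local} produces one frame for each chart of the resolution. Section \ref{s:general} proves the results for $1<p<\infty$, and Section \ref{s:one} treats $p=1$.

\section{Preliminaries}\label{s:prelim}

\noindent$\bullet$ We write $B$ for the closed unit ball of $\R^n$, and $\|Q\|:=\sup_B|Q|$ for a polynomial $Q$. All the polynomials on $\R^n$ to which this norm is applied have degree at most $\deg P$, so it is equivalent to any other norm.

\smallskip\noindent$\bullet$ A polynomial $Q$ is \emph{concise} if $\partial_vQ\not\equiv0$ for every non-zero $v\in\R^n$. After a linear change of variables, a non-constant polynomial is a concise polynomial of the first $k$ variables, for some $k\ge1$.

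\smallskip\noindent$\bullet$ The affine map $\eta\mapsto A\eta+\xi$ and the affine vector field $\eta\mapsto E\eta+e$ are identified with the matrices
$$
g=\begin{pmatrix}A&\xi\\0&1\end{pmatrix}\qquad\text{and}\qquad Y=\begin{pmatrix}E&e\\0&0\end{pmatrix}.
$$
We write $Y\cdot Q$ for the derivative of $Q$ along $Y$. Affine functions are identified with row vectors of length $n+1$, so that $\ell\circ g$ is the product $\ell g$.

\smallskip\noindent$\bullet$ A function on $(0,1)^n$ is \emph{monomial} if it equals $u^\beta U(u)$, where $\beta\in\Z^n$ and $U$ is real analytic and nowhere zero in a neighbourhood of $[0,1]^n$. The next lemma is a standard consequence of Hironaka's theorems.

\begin{lemma}\label{lem:charts}
Let $\vp_1,\dots,\vp_r$ be real semialgebraic functions on $\R^n$. There are finitely many maps $\pi:(0,1)^n\to\R^n$, whose images have dense union, such that each $\vp_k\circ\pi$ is monomial or identically zero.
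\end{lemma}

\begin{proof}
A dense subset of $\R^n$ is a finite union of open semialgebraic cells, on each of which every $\vp_k$ is continuous and either identically zero or nowhere zero. Fix such a cell $W$ and discard the functions that vanish on it. Let
$$
\rho(\xi):=\min\{\operatorname{dist}(\xi,\R^n\setminus W),\,(1+|\xi|)^{-1}\}.
$$
Embed $W$ in a Euclidean space by means of the bounded functions
$$
\frac{\xi}{1+|\xi|},\qquad \rho,\qquad a_k:=\frac{\vp_k}{1+|\vp_k|},\qquad b_k:=\frac1{1+|\vp_k|}.
$$
The closure $\Gamma$ of the image is a compact semialgebraic set of dimension $n$, and the image itself is $\Gamma\cap\{\rho\neq0\}$.

By the uniformization theorem \cite[Theorem 0.1]{BM}, there is an analytic map from a compact analytic manifold of dimension $n$ onto $\Gamma$. Discard the components on which $\rho\equiv0$. By \cite[Section 4]{BM}, after composing with a further proper surjective analytic map between manifolds of dimension $n$, the function $\rho\prod a_kb_k$ is locally a unit times a product of powers of the coordinates. The same is then true of each of its factors.

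Cover the manifold by finitely many small coordinate cubes of this kind and cut them into open orthants. On each orthant $\rho\ne0$, so we obtain a map to $W$, and $\vp_k=a_k/b_k$ is monomial. The orthants have dense union, hence their images have dense union in $W$.
\end{proof}

\section{About multipliers}\label{s:mult}

All symbols in this paper are bounded and continuous. We write $\|m\|_{M_p}$ for the norm of $m(D)$ on $L^p$, and $m\in M_p$ when it is finite. The same notation is used for diagonal $J\times J$ matrices of symbols, acting on $L^p(\R^n;\C^J)$ with the Hermitian norm on $\C^J$. We use the following classical facts.

\smallskip\noindent$\bullet$ A point $z$ lies outside $\sigma_p(P)$ if and only if $z\notin\Sigma$ and $(P-z)^{-1}\in M_p$ \cite[Chapter 4]{Sch}.

\smallskip\noindent$\bullet$ The scalar multipliers form an algebra, and $M_1\subset M_p=M_{p'}$ for $1<p<\infty$. The elements of $M_1$ are the Fourier transforms of finite measures \cite{Hor}.

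\smallskip\noindent$\bullet$ (Marcinkiewicz theorem, \cite[Chapter IV]{St1}.) If $m$ is smooth and $1<q<\infty$, then
$$
\|m\|_{M_q}\le C_q\max_{\gamma\in\{0,1\}^n}\ \sup_\xi|\xi^\gamma\partial^\gamma m(\xi)|.
$$

\smallskip
The next lemma is also classical. Point (iii) is de Leeuw's theorem \cite{dL}, and point (iv) is the observation of Y.~Meyer used in \cite{Fef}.

\begin{lemma}\label{lem:basic}
Let $1\le p<\infty$. In {\rm(i)--(iii)} the symbols may be scalar or diagonal.

{\rm(i)} The norm $\|m\|_{M_p}$ is unchanged by invertible affine changes of variables, and by adding variables on which $m$ does not depend.

{\rm(ii)} If $m_k\to m$ pointwise and boundedly, then $\|m\|_{M_p}\le\liminf\|m_k\|_{M_p}$.

{\rm(iii)} If $a:\R^k\to\R^n$ is affine and $k\le n$, then $\|m\circ a\|_{M_p}\le\|m\|_{M_p}$.

{\rm(iv)} If $m$ is scalar and $\eta_1,\dots,\eta_J\in\R^n$, then $\|\diag(m(\cdot+\eta_j))\|_{M_p}\le\|m\|_{M_p}$.
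\end{lemma}

\begin{proof}
Point (i) follows from changes of variables, modulation and Fubini's theorem. Point (ii) is Fatou's lemma, applied to $m_k(D)f$ for a Schwartz function $f$. For (iii), the composition of $a$ with the projection $\R^n\to\R^k$ is a limit of invertible affine maps, so (i) and (ii) apply. For (iv), averaging over linear combinations with independent complex Gaussian coefficients shows that $m(D)$ has the same norm on $L^p(\R^n;\C^J)$ as on $L^p(\R^n)$. Modulating each component separately is an isometry of that space.
\end{proof}

The following is a form of Fefferman's argument \cite{Fef}. It was first applied to resolvents by Kenig and Tomas \cite{KT2}.

\begin{lemma}\label{lem:besicovitch}
Let $2<p<\infty$. Let $f:\R\to\C$ be continuous, not identically zero, and tend to $0$ at infinity. Then the $M_p$ norms of the symbols
$$
\R^2\ni(a,b)\longmapsto\diag\big(f(a-s_jb)\big)_{j=1}^J
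$$
are unbounded as $J$ and the real numbers $s_1,\dots,s_J$ vary.
\end{lemma}

\begin{proof}
Let $k$ be the convolution kernel of $f(D)$. Since $f$ is not a polynomial, the support of the distribution $k$ contains a non-zero point. By Lemma \ref{lem:basic}(i) we may dilate $f$ by a non-zero real factor, and so assume that this point is $2$. Choose $\vp\in C_c^\infty(-\frac14,\frac14)$ with $(k*\vp)(2)\neq0$.

Let $\ve>0$. The Besicovitch construction \cite[Chapter X, Theorem 1]{St2} gives a number $\delta>0$ and $\delta^{-1}$ rectangles $R_j$ of size $1\times\delta$ with the following properties. Their union $U$ has measure less than $\ve$. The rectangles $R_j':=R_j-2e_j$ are pairwise disjoint, where $e_j$ is a suitable unit vector along the long side of $R_j$. We keep at least one hundredth of the rectangles and rotate the plane, so that each $e_j$ is a positive multiple of a vector $(1,-s_j)$ with $|s_j|\le\frac1{10}$.

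Let $x_j$ be the centre of $R_j'$. In the coordinates $x=x_j+t(1,-s_j)+re_j^\perp$, put
$$
\psi_j(x):=\vp(t)\,\mathbf 1_{\{|r|\le\delta/2\}} .
$$
This function is supported in $R_j'$, so $\|(\sum|\psi_j|^2)^{1/2}\|_p\le\|\vp\|_\infty$. The operator $T_j:=f(D_1-s_jD_2)$ is convolution with $k$ in the variable $t$, so
$$
T_j\psi_j=(k*\vp)(t)\,\mathbf 1_{\{|r|\le\delta/2\}}.
$$
The points with $|t-2|\le\frac14$ and $|r|\le\delta/2$ lie in $R_j$. Hence $\int_{R_j}|T_j\psi_j|^2\ge c\,\delta$, with $c>0$ independent of $\ve$. If the norms in the statement were bounded by $C$, H\"older's inequality would give
$$
\frac{c}{100}\le\int_U\sum_j|T_j\psi_j|^2\le\ve^{1-2/p}\,C^2\|\vp\|_\infty^2 .
$$
This is false for small $\ve$.
\end{proof}

\section{Some elementary facts on ellipsoids}\label{s:ell}

We attach to each point an ellipsoid on which $P$ has bounded variation, and on which it varies appreciably in every direction.

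\begin{lemma}\label{lem:ellipsoid}
Let $P$ be concise. There exist $c>0$ and a semialgebraic map $\xi\mapsto A(\xi)$ from $\R^n$ to the positive definite symmetric matrices, such that the polynomials
$$
Q_\xi(\eta):=P(\xi+A(\xi)\eta)-P(\xi)
$$
satisfy
$$
\|Q_\xi\|\le2\qquad\text{and}\qquad\|\partial_vQ_\xi\|\ge c|v|\quad\text{for all }v\in\R^n .
$$
\end{lemma}

\begin{proof}
Fix $\xi$. Let $\rho\in(0,\infty)$ be the largest radius such that $|P-P(\xi)|\le1$ on $\xi+\rho B$. Call a symmetric matrix $A$ \emph{admissible} if $A\ge\rho\,\mathrm{Id}$ and $|P-P(\xi)|\le2$ on $\xi+AB$.

The admissible matrices form a non-empty closed set. If this set were unbounded, then by convexity and a passage to the limit, $P$ would be bounded on a cylinder $\xi+\frac\rho2B+\R v$ with $|v|=1$. This would force $\partial_vP\equiv0$. So there is an admissible matrix of maximal determinant. By semialgebraic choice we can select one, $A=A(\xi)$, depending semialgebraically on $\xi$. The polynomial $Q=Q_\xi$ satisfies $\|Q\|\le2$.

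Let $|v|=1$ and $L\ge2$. Define a positive definite matrix $A'$ by
$$
A'^2=\rho^2\,\mathrm{Id}+A\big(L^{-2}\,\mathrm{Id}+L^{2n}vv^T\big)A .
$$
Then $A'\ge\rho\,\mathrm{Id}$ and $\det A'\ge L\det A$. In particular $A'$ is not admissible. Comparing support functions gives
$$
A'B\subset\rho B+L^{-1}AB+[-L^n,L^n]\,Av .
$$
Every point of $A'B$ is therefore of the form $A(a+b/L+\tau v)$, with $Aa\in\rho B$, $b\in B$ and $|\tau|\le L^n$. Here $|a|\le1$ and $|Q(a)|\le1$. By the equivalence of norms,
$$
|Q(a+b/L+\tau v)|\le1+\frac{C}{L}+C_L\|\partial_vQ\|,
$$
where $C$ depends only on $n$ and $\deg P$, and $C_L$ depends also on $L$. Fix $L\ge2$ with $C/L\le\frac12$. Since $A'$ is not admissible, we must have $C_L\|\partial_vQ\|>\frac12$.
\end{proof}

\section{The Rigidity Lemma}\label{s:rigid}

In this section and the next one we work under the following assumption.

\medskip\noindent
{\bf Hypothesis.} {\em The polynomial $P$ is concise. There exist $2<p<\infty$ and a continuous function $F:\Sigma\to\C$, nowhere zero and tending to $0$ at infinity, such that $F(P)\in M_p$.}

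\medskip
The main example is $F(w)=(w-z)^{-1}$ with $z\notin\sigma_p(P)$.

Let $\cX$ be the closure, in the space of polynomials of degree at most $\deg P$, of the set of all $P\circ g$ with $g$ an invertible affine map of $\R^n$. Every $R\in\cX$ takes its values in $\Sigma$. By Lemma \ref{lem:basic}(i) and (ii),
\begin{equation}\label{eq:limit}
F(R)\in M_p\qquad\text{for all }R\in\cX .
\end{equation}

We call the next statement the \emph{Rigidity Lemma}. It is the only place in the proof of (M) where the multiplier property is used.

\begin{lemma}\label{lem:rigid}
Let $R\in\cX$ be concise, and let $Y$ be a real affine vector field whose matrix is nilpotent. If $Y\cdot R=0$, then $Y=0$.
\end{lemma}

\begin{proof}
Let $E$ be the linear part of $Y$. If $E=0$, then $Y$ is a constant field, and it vanishes because $R$ is concise.

Suppose that $E\neq0$. Since $E$ is nilpotent, we have $n\geq 2$, and there are vectors $w_1\neq0$ and $w_2$ with
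$$
Ew_2=w_1,\qquad Ew_1=0 .
$$
Since $R$ is concise, there is a point $\eta_0$ such that the polynomial $q(a):=R(\eta_0+aw_1)$ is not constant. The function $f:=F\circ q$ is then continuous, nowhere zero, and tends to $0$ at infinity.

Let $m:=F(R)$, which lies in $M_p$ by \eqref{eq:limit}. It is invariant under the flow $e^{sY}$. With $\eta_s:=e^{sY}\eta_0$, this gives
$$
m(\eta_s+aw_1+bw_2)=m\big(\eta_0+(a-sb)w_1+bw_2\big).
$$

Let $s_1,\dots,s_J$ be real numbers and let $\ve>0$. Apply Lemma \ref{lem:basic}(iv) with the points $\eta_{s_j/\ve}$, and then Lemma \ref{lem:basic}(iii) with the map $(a,b)\mapsto aw_1+\ve bw_2$. We find that the symbol
$$
(a,b)\longmapsto\diag\Big(m\big(\eta_0+(a-s_jb)w_1+\ve bw_2\big)\Big)_{j=1}^J
$$
has norm at most $\|m\|_{M_p}$. Letting $\ve\to0$, the same bound holds for $\diag(f(a-s_jb))$. This contradicts Lemma \ref{lem:besicovitch}.
\end{proof}

\section{Local model}\label{s:local}

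We keep the Hypothesis of Section \ref{s:rigid}. Let $A(\xi)$ be given by Lemma \ref{lem:ellipsoid}. We apply Lemma \ref{lem:charts} to the coordinates of $\xi$, the entries of $A(\xi)$, the determinant of $A(\xi)$, and $1+|P(\xi)|^2$. Throughout this section we fix one of the resulting maps $\pi$. For $u\in(0,1)^n$ we put
$$
g(u):=\begin{pmatrix}A(\pi(u))&\pi(u)\\0&1\end{pmatrix},\qquad R_u:=P\circ g(u)\in\cX .
$$
By Lemma \ref{lem:ellipsoid},
\begin{equation}\label{eq:R}
\|R_u\|\le2+|P(\pi(u))|,\qquad\|\partial_vR_u\|\ge c|v|\quad\text{for all }v\in\R^n .
\end{equation}

Let $\cM$ be the ring of functions $u^{-\gamma}\psi(u)$, with $\gamma\in\N^n$ and $\psi$ analytic in a neighbourhood of $[0,1]^n$. Such a function has a well defined order of pole along each face $\{u_i=0\}$. The faces are connected, so by the identity theorem this order can be read near any one point of the face. The entries of $g$ and the coefficients of $R_u$ belong to $\cM$. So do the entries of $g^{-1}$, because $\det g$ is monomial.

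The function $1+|P\circ\pi|^2$ is monomial and at least $1$. Hence
\begin{equation}\label{eq:tau}
1+|P(\pi(u))|^2=u^{-\tau}U(u),
\end{equation}
with $\tau\in\N^n$ and $U$ a unit. Let
$$
I:=\{i:\tau_i=0\}
$$
be the set of faces along which $P$ is generically finite. Define a point $o$ by $o_i=0$ for $i\in I$ and $o_j=\frac12$ for $j\notin I$. We use the coordinates $t:=u-o$ and the Euler vector fields
$$
V_j:=t_j\,\frac{\partial}{\partial u_j},\qquad j=1,\dots,n .
$$
Each $V_j$ maps $\cM$ to itself. For $i\in I$, it does not increase the order of pole along $\{u_i=0\}$.

\smallskip
The argument for nilpotence in the next proof is the classical one from the theory of regular singular connections, see \cite[Section 11]{Kat}.

\begin{lemma}\label{lem:log}
For each $j$, the matrix $g^{-1}V_jg$ is analytic at $o$.
\end{lemma}

\begin{proof}
Let $V=V_j$ and $X:=g^{-1}Vg$. It is enough to show that $X$ has no pole along $\{u_i=0\}$ for $i\in I$. Suppose that it has a pole of order $k\ge1$ along such a face. Near the interior of that face we write
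$$
X=u_i^{-k}\big(Y+O(u_i)\big).
$$
Here $Y$ is an analytic function of the other variables, not identically zero, with values in the real affine vector fields.

We first show that $Y$ is nilpotent. Let $X_r:=g^{-1}V^rg$. Since $V$ does not increase the order of pole, the order of pole of $X_r$ along the face is bounded independently of $r$. On the other hand $X_{r+1}=XX_r+VX_r$, so by induction
$$
X_r=u_i^{-kr}\big(Y^r+O(u_i)\big).
$$
Hence $Y^r=0$ for large $r$.

Now let $u^0$ be an interior point of the face with $Y(u^0)\ne0$. Since $i\in I$, formulas \eqref{eq:R} and \eqref{eq:tau} show that the coefficients of $R_u$ are bounded near $u^0$. They are therefore analytic at $u^0$. The limit $R:=R_{u^0}$ belongs to $\cX$, and it is concise by \eqref{eq:R}.

The chain rule gives $VR_u=X\cdot R_u$. Multiplying by $u_i^k$ and letting $u\to u^0$, we obtain $Y(u^0)\cdot R=0$. This contradicts the Rigidity Lemma \ref{lem:rigid}.
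\end{proof}

Let $\cO:=\R\{t\}$ be the local ring of analytic germs at $o$, with maximal ideal $\mathfrak m$. Let $\cL$ be the $\cO$-module of row vectors $\lambda$ of meromorphic germs such that $\lambda g$ is analytic at $o$. One should think of its elements as the families of affine functions which stay bounded on the ellipsoids $g(u)B$.

The module $\cL$ is free of rank $n+1$, with basis the rows of $g^{-1}$. The last of these rows is the constant function $1$. Moreover
$$
\cL\subset\cL':=t^{-\gamma}\cO^{n+1}
$$
for some $\gamma\in\N^n$ supported in $I$.

The next lemma is a simple case of the normal form of logarithmic connections, compare \cite{GL}. We give a direct proof.

\begin{lemma}\label{lem:basis}
There exist a frame $\ell=(\ell_1,\dots,\ell_n)$, independent of $u$, and exponents $\beta_1,\dots,\beta_n\in\Z^n$ supported in $I$, such that
$$
u^{\beta_1}\ell_1,\ \dots,\ u^{\beta_n}\ell_n,\ 1
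$$
is a basis of $\cL$.
\end{lemma}

\begin{proof}
For $\lambda\in\cL$ we have
$$
(V_j\lambda)g=V_j(\lambda g)-(\lambda g)(g^{-1}V_jg).
$$
By Lemma \ref{lem:log}, the module $\cL$ is thus stable under every $V_j$.

Expand $\lambda\in\cL$ as $\sum_{\beta\ge-\gamma}t^\beta\lambda_\beta$, with constant row vectors $\lambda_\beta$. Fix an exponent $\beta$ and an integer $r$. Choose a real polynomial $\theta$ with $\theta(\beta)=1$ which vanishes at the finitely many other exponents $\beta'\geq-\gamma$ with $|\beta'+\gamma|<r$. Then
$$
\theta(V_1,\dots,V_n)\lambda-t^\beta\lambda_\beta\in\mathfrak m^r\cL' .
$$
By Krull's intersection theorem, every submodule of $\cL'$ is closed in the $\mathfrak m$-adic topology. Hence $t^\beta\lambda_\beta\in\cL$. By the same theorem, $\lambda$ belongs to the submodule generated by its terms $t^\beta\lambda_\beta$.

So $\cL$ is generated by monomials times constant vectors. The element $1$ is non-zero in $\cL/\mathfrak m\cL$. By Nakayama's lemma we can complete it to a basis of $\cL$ with generators $t^{\beta_1}\ell_1,\dots,t^{\beta_n}\ell_n$ of this form. It follows that
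$$
t^{\beta_1+\dots+\beta_n}\,\det(\ell_1,\dots,\ell_n,1)\,\det g
$$
is a unit of $\cO$. In particular $\ell$ is a frame.

Finally let $j\notin I$. The $j$-th components of the $\beta_k$ are non-negative. Their sum is zero, because at $o$ the function $\det g$ is a unit times a monomial in the variables $t_i$, $i\in I$. So the $\beta_k$ are supported in $I$, and $t^{\beta_k}=u^{\beta_k}$.
\end{proof}

\begin{proposition}\label{prop:local}
Let $\ell$ be the frame of Lemma \ref{lem:basis}. There exist $C,N$ such that $S_\ell\le C(1+|P|)^N$ on the image of $\pi$.
\end{proposition}

\begin{proof}
Call a function of $u\in(0,1)^n$ \emph{moderate} if it is bounded by a constant times a power of $1+|P(\pi(u))|$. Moderate functions form a ring. By \eqref{eq:tau}, an element of $\cM$ which has no pole along the faces $\{u_i=0\}$, $i\in I$, is moderate.

Let $h(u)$ be the affine map $\eta\mapsto y$ given by
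$$
y_k=u^{\beta_k}\,\ell_k(g(u)\eta),\qquad k=1,\dots,n .
$$
The entries of $h$ and $h^{-1}$ belong to $\cM$. By Lemma \ref{lem:basis} they are analytic at $o$. Since $o$ lies on every face $\{u_i=0\}$ with $i\in I$, they have no pole along these faces. So they are moderate on the whole of $(0,1)^n$.

Write $P=\sum c_\alpha\ell^\alpha$. Then
$$
R_u\big(h(u)^{-1}y\big)=\sum_\alpha\Big(c_\alpha\prod_k u^{-\alpha_k\beta_k}\Big)y^\alpha .
$$
By \eqref{eq:R}, the coefficients of this polynomial in $y$ are moderate. Evaluate each term at the point $y=h(u)(0)$, whose coordinates $u^{\beta_k}\ell_k(\pi(u))$ are moderate. We find that each $c_\alpha\ell^\alpha(\pi(u))$ is moderate.
\end{proof}

\section{General case}\label{s:general}

The polynomial $P$ is now arbitrary. For a smooth function $F$ on $\C=\R^2$ and $K\ge0$, let
$$
\|F\|_{(K)}:=\max_{|\gamma|\le n}\ \sup_{w\in\C}\,(1+|w|)^K|\partial^\gamma F(w)| .
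$$

\begin{theorem}\label{thm:criterion}
The following conditions are equivalent.

{\rm(a)} $P$ satisfies condition {\rm(M)}.

{\rm(b)} There exists $K$ such that $\|F(P)\|_{M_q}\le C_q\|F\|_{(K)}$ for all $1<q<\infty$ and all smooth $F:\C\to\C$.

{\rm(c)} There exist $p\in[1,\infty)$, $p\neq2$, and a continuous function $F:\Sigma\to\C$, nowhere zero and tending to $0$ at infinity, such that $F(P)\in M_p$.

\smallskip\noindent
If they hold, then $\sigma_p(P)=\Sigma$ for all $p$ in a neighbourhood of $2$. If they fail, then $\sigma_p(P)=\C$ for all $p\in[1,\infty)$ with $p\ne2$.
\end{theorem}

\begin{proof}
Everything is clear when $P$ is constant, so we assume that it is not.

\smallskip
(c)$\Rightarrow$(a). By Lemma \ref{lem:basic}(i) we may discard the variables on which $P$ does not depend. A frame in the remaining variables can be completed to a frame of $\R^n$ without changing $S_\ell$. So we may assume that $P$ is concise. Since $M_1\subset M_q=M_{q'}$ for $1<q<\infty$, we may also assume that $p>2$. The Hypothesis of Section \ref{s:rigid} is then satisfied.

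Proposition \ref{prop:local} gives one frame for each of the finitely many maps $\pi$. With these frames, the inequality (M) holds on a dense set. It holds everywhere by continuity.

\smallskip
(a)$\Rightarrow$(b). We may take $C,N\ge1$ in (M). Suppose first that $F$ is supported in $\{|w|\le T\}$, and let $\lambda:=C(1+T)^N$. Fix $\chi\in C_c^\infty(-1,2)$ equal to $1$ on $[0,1]$. Enumerate the functions $S_\ell$, $\ell\in\Lambda$, as $S_1,\dots,S_r$, and put $\chi_j:=\chi(S_j/\lambda)$. By (M), at each point where $F(P)\neq0$, one of the $\chi_j$ equals $1$. Hence
\begin{equation}\label{eq:partition}
F(P)=\sum_{j=1}^r\chi_jF(P)\prod_{i<j}(1-\chi_i).
\end{equation}

Let $y$ denote the coordinates of the $j$-th frame. The operator $y^\gamma\partial_y^\gamma$ multiplies each monomial by a constant, so
$$
|y^\gamma\partial_y^\gamma S_j|\le C_\gamma S_j,\qquad|y^\gamma\partial_y^\gamma P|\le C_\gamma S_j^{1/2}.
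$$
Moreover $S_j\le2\lambda$ on the support of $\chi_j$. The chain rule and the Marcinkiewicz theorem, applied in the coordinates $y$, give
$$
\|\chi_j\|_{M_q}\le C_q,\qquad\|\chi_jF(P)\|_{M_q}\le C_q\,\lambda^{n/2}\|F\|_{(0)} .
$$
Since $M_q$ is an algebra, \eqref{eq:partition} yields
\begin{equation}\label{eq:compact}
\|F(P)\|_{M_q}\le C_q\,(1+T)^{nN/2}\,\|F\|_{(0)} .
\end{equation}
A smooth dyadic partition of unity in $w$ now gives (b), with $K=nN/2+1$.

\smallskip
(b)$\Rightarrow$(c). Take $F(w)=e^{-|w|^2}$.

\smallskip
If $z\notin\sigma_p(P)$ for some $p\ne2$, then (c) holds with $F(w)=(w-z)^{-1}$. This proves the last assertion.

Finally assume (a), and let $z\notin\Sigma$. Cutting off $(w-z)^{-1}$ near $z$ and decomposing dyadically, we write $(P-z)^{-1}=\sum_{k\ge0}F_k(P)$. Here $F_k$ is supported in $\{|w|\le2^{k+1}\}$, and $\|F_k\|_{(0)}\le C_z2^{-k}$. Thus
$$
\|F_k(P)\|_{M_2}\le C_z2^{-k},\qquad\|F_k(P)\|_{M_4}\le C_z'\,2^{knN/2},
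$$
the second bound coming from \eqref{eq:compact}. By interpolation and duality, the series converges in $M_p$ for all $p$ in a neighbourhood of $2$ which does not depend on $z$.
\end{proof}

We now reach the main result. Its last step, a finite expansion of the resolvent, is the usual one for symbols tending to infinity.

\begin{theorem}\label{thm:main}
For every polynomial $P$ on $\R^n$ and every $1\le p<\infty$, either $\sigma_p(P)=\Sigma$ or $\sigma_p(P)=\C$.
\end{theorem}

\begin{proof}
The case $p=2$ is Plancherel's theorem, and the case $p=1$ is treated in Section \ref{s:one}. Let $1<p<\infty$ with $p\ne2$, and suppose that there is a point $z_0\notin\sigma_p(P)$. Then the conditions of Theorem \ref{thm:criterion} hold. Let $K$ be an integer as in (b).

For $z\notin\Sigma$ we have
\begin{equation}\label{eq:resolvent}
\frac1{P-z}=\sum_{j=0}^{K-1}\frac{(z-z_0)^j}{(P-z_0)^{j+1}}+\frac{(z-z_0)^K}{(P-z_0)^K(P-z)} .
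\end{equation}
The terms of the sum lie in $M_p$, since $(P-z_0)^{-1}$ does. The points $z$ and $z_0$ lie outside the closed set $\Sigma$. Cutting off near them, we can write the last term as $F(P)$, with $F$ smooth and $\|F\|_{(K)}<\infty$. It lies in $M_p$ by (b). Hence $z\notin\sigma_p(P)$.
\end{proof}

\begin{corollary}\label{cor:homogeneous}
Let $P$ be homogeneous of degree $d\ge1$. If its real zero set is not a finite union of linear subspaces, then $\sigma_p(P)=\C$ for all $p\ne2$.
\end{corollary}

\begin{proof}
Suppose that (M) holds. For $\ell\in\Lambda$, let $\ell'$ be the frame formed by the linear parts of the $\ell_k$. If $P=\sum c_\alpha\ell^\alpha$, then $P=\sum_{|\alpha|=d}c_\alpha\ell'^{\alpha}$. Let $Z_\ell$ be the common zero set of the terms of this last sum. It is a finite union of linear subspaces, contained in $\{P=0\}$.

Conversely, let $P(\xi)=0$. By (M) there is an $\ell\in\Lambda$ such that $S_\ell(s\xi)$ is bounded along a sequence $s\to\infty$. Dividing by $s^{2d}$ shows that $\xi\in Z_\ell$. So $\{P=0\}=\bigcup_\ell Z_\ell$, contrary to the assumption. Thus (M) fails, and Theorem \ref{thm:criterion} applies.
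\end{proof}

\begin{corollary}\label{cor:evolution}
Let $P$ be real, and let $p\in[1,\infty)$ with $p\neq2$.

{\rm(i)} If $P\ge0$ and $e^{-P}\in M_p$, then $e^{-tP}\in M_q$ for all $t>0$ and all $1<q<\infty$.

{\rm(ii)} If $e^{it_0P}(1+P^2)^{-s}\in M_p$ for some $t_0\in\R$ and some $s>0$, then there exists $K$ such that
$$
\|e^{itP}(1+P^2)^{-K}\|_{M_q}\le C_q(1+|t|)^n\qquad\text{for all }t\in\R\text{ and }1<q<\infty .
$$
\end{corollary}

\begin{proof}
In both cases condition (c) of Theorem \ref{thm:criterion} holds, and hence so does (b). For (i), apply (b) to a Schwartz function on $\C$ which equals $e^{-tw}$ on $[0,\infty)$. For (ii), apply it to $e^{it\operatorname{Re}w}(1+|w|^2)^{-K}$.
\end{proof}

\section{The case $p=1$}\label{s:one}

The Marcinkiewicz theorem is not available on $L^1$. However, condition (M) allows us to show that the hypothesis of Iha and Schubert is necessary in this case.

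\begin{proposition}\label{prop:one}
Let $P$ be concise. If $\sigma_1(P)\neq\C$, then $|P(\xi)|\to\infty$ as $|\xi|\to\infty$.
\end{proposition}

\begin{proof}
Let $z_0\notin\sigma_1(P)$. By Theorem \ref{thm:criterion}, condition (M) holds. Suppose that $P$ is bounded along a sequence tending to infinity. Passing to a subsequence, one of the functions $S_\ell$ is bounded along it. We use $y=\ell(\xi)$ as coordinates, and write $P=\sum_{\alpha\in\mathcal A}c_\alpha y^\alpha$ with all $c_\alpha\neq0$. After a small perturbation, no coordinate vanishes at any point of the sequence.

The points $x=(\log|y_1|,\dots,\log|y_n|)$ coming from the sequence lie in a polyhedron
$$
\{x\in\R^n:\ \alpha\cdot x\le C\ \text{ for all }\alpha\in\mathcal A\},
$$
and some coordinate $x_i$ is unbounded from above on it. So the polyhedron has a recession direction $w$ with $w_i>0$. This means that $\alpha\cdot w\le0$ for all $\alpha\in\mathcal A$.

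Since $P$ is concise, some $\alpha\in\mathcal A$ has $\alpha_i>0$. Increase $w_i$, if necessary, until equality $\alpha\cdot w=0$ first holds for one such $\alpha$. Then
$$
Q(y):=\lim_{s\to\infty}P(s^{w_1}y_1,\dots,s^{w_n}y_n)=\sum_{\alpha\cdot w=0}c_\alpha y^\alpha
$$
depends on $y_i$, and it is invariant under the dilations $\diag(s^{w_k})$.

By Lemma \ref{lem:basic}, the function $(Q-z_0)^{-1}$ belongs to $M_1$. It is the Fourier transform of a finite measure $\mu$, which is invariant under the same dilations. Since $w_i\ne0$, the disjoint slabs $\{2^k\le|x_i|<2^{k+1}\}$, $k\in\Z$, all have the same $|\mu|$-measure, which must be zero. So $\mu$ is concentrated on $\{x_i=0\}$. Then $Q$ does not depend on $y_i$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Suppose that $z_0\notin\sigma_1(P)$. We may assume that $P$ is not constant and, by Lemma \ref{lem:basic}(i), that it is concise. By Proposition \ref{prop:one} and the Tarski--Seidenberg theorem, there is an $\ve>0$ such that $|P(\xi)|\ge|\xi|^\ve$ for large $|\xi|$.

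Let $z\notin\Sigma$. For $K$ large, the last term of \eqref{eq:resolvent} belongs to the Sobolev space $H^n(\R^n)$, so it is the Fourier transform of an integrable function. The other terms lie in $M_1$. Hence $z\notin\sigma_1(P)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR1} E. Albrecht and W. J. Ricker, \emph{Local spectral properties of constant coefficient differential operators in $L^p(\R^N)$}, J. Operator Theory 24 (1990), 85--103.

\bibitem{AR2} E. Albrecht and W. J. Ricker, \emph{Functional calculi and decomposability of unbounded multiplier operators in $L^p(\R^N)$}, Proc. Edinburgh Math. Soc. 38 (1995), 151--166.

\bibitem{AR3} E. Albrecht and W. J. Ricker, \emph{On $p$-dependent local spectral properties of certain linear differential operators in $L^p(\R^N)$}, Studia Math. 130 (1998), 23--52.

\bibitem{Bal} E. Balslev, \emph{The essential spectrum of elliptic differential operators in $L^p(R_n)$}, Trans. Amer. Math. Soc. 116 (1965), 193--217.

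\bibitem{BM} E. Bierstone and P. D. Milman, \emph{Semianalytic and subanalytic sets}, Publ. Math. IH\'ES 67 (1988), 5--42.

\bibitem{Fef} C. Fefferman, \emph{The multiplier problem for the ball}, Ann. of Math. 94 (1971), 330--336.

\bibitem{GL} R. G\'erard and A. H. M. Levelt, \emph{Sur les connexions \`a singularit\'es r\'eguli\`eres dans le cas de plusieurs variables}, Funkcial. Ekvac. 19 (1976), 149--173.

\bibitem{Hor} L. H\"ormander, \emph{Estimates for translation invariant operators in $L^p$ spaces}, Acta Math. 104 (1960), 93--140.

\bibitem{IS} F. T. Iha and C. F. Schubert, \emph{The spectrum of partial differential operators on $L^p(R^n)$}, Trans. Amer. Math. Soc. 152 (1970), 215--226.

\bibitem{Kat} N. M. Katz, \emph{Nilpotent connections and the monodromy theorem: applications of a result of Turrittin}, Publ. Math. IH\'ES 39 (1970), 175--232.

\bibitem{KT1} C. E. Kenig and P. A. Tomas, \emph{On conjectures of Rivi\`ere and Strichartz}, Bull. Amer. Math. Soc. (N.S.) 1 (1979), 694--697.

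\bibitem{KT2} C. E. Kenig and P. A. Tomas, \emph{$L^p$ behavior of certain second order partial differential operators}, Trans. Amer. Math. Soc. 262 (1980), 521--531.

\bibitem{dL} K. de Leeuw, \emph{On $L_p$ multipliers}, Ann. of Math. 81 (1965), 364--379.

\bibitem{Rui} A. Ruiz, \emph{$L^p$-boundedness of a certain class of multipliers associated with curves on the plane, I and II}, Proc. Amer. Math. Soc. 87 (1983), 271--276 and 277--282.

\bibitem{Sch} M. Schechter, \emph{Spectra of partial differential operators}, second edition, North-Holland, 1986.

\bibitem{St1} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{St2} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{Zaf} M. Zafran, \emph{The spectra of multiplier transformations on the $L_p$ spaces}, Ann. of Math. 103 (1976), 355--374.

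\end{thebibliography}
\end{document}
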